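# Global smooth solutions in nonlinear thermoelasticity on bounded domains without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove small-data global existence and decay for the quasilinear system of classical thermoelasticity with Dirichlet conditions on a generic bounded domain in two or three dimensions. No symmetry, null condition or mechanical damping is assumed. In the plane, the conclusion holds exactly when Dafermos' spectral condition does. In three dimensions, the main step is to prove that the linear system decays polynomially on generic domains.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded connected $C^\infty$ domain with boundary $\Gamma$ and outer normal $\nu$. The displacement $u$ and absolute temperature $1+\theta$ of a clamped thermoelastic body obeying Fourier's law satisfy
$$
u_{tt}=\operatorname{div}\psi_F(\nabla u,\theta),\qquad -(1+\theta)\,\partial_t\psi_\theta(\nabla u,\theta)=\kappa\Delta\theta,\qquad u|_\Gamma=0,\quad\theta|_\Gamma=0. \tag{1.1}
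$$
The free energy $\psi$ is any smooth function near $0$ with
$$
\psi(F,\theta)=\mu|F^{\rm sym}|^2+\tfrac\lambda2(\operatorname{tr}F)^2-\gamma\theta\operatorname{tr}F-\tfrac c2\theta^2+O(|F|^3+|\theta|^3),
$$
where $\mu,\lambda+2\mu,c,\kappa>0$ and $\gamma\ne0$. The question is whether heat conduction alone prevents small smooth solutions from breaking down. The difficulty for $d\geq2$ is that linear shear waves produce no heat in the interior.

Write $\|\cdot\|$ for the $L^2(\Omega)$ norm, and put $\Delta^*=\mu\Delta+(\lambda+\mu)\nabla\operatorname{div}$ and $U=(u,u_t,\theta)$. The linearization is $U_t=\mathcal AU$, where
$$
\mathcal A(u,v,\theta)=\big(v,\ \Delta^*u-\gamma\nabla\theta,\ c^{-1}(\kappa\Delta\theta-\gamma\operatorname{div}v)\big)
$$
acts on $\mathcal H=H_0^1\times L^2\times L^2$ with norm
$$
\|(u,v,\theta)\|_{\mathcal H}^2=\mu\|\nabla u\|^2+(\lambda+\mu)\|\operatorname{div}u\|^2+\|v\|^2+c\|\theta\|^2 .
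$$
With domain $(H^2\cap H^1_0)\times H_0^1\times(H^2\cap H_0^1)$, the operator $\mathcal A$ has a compact inverse and generates a contraction semigroup. Dafermos [Da] showed that all its orbits tend to zero exactly when the following condition holds.

**(D)** No nonzero divergence-free vector field $w\in H_0^1(\Omega)$ is an eigenfunction of $\Delta$.

Discs, annuli and bodies of revolution violate (D), because they carry azimuthal eigenfields.

### Previous results

For the nonlinear problem:

- On intervals, small-data global existence is due to Slemrod [Sl] and, for Dirichlet conditions, to Racke and Shibata [RS].
- On bounded domains with $d\ge2$, Jiang, Muñoz Rivera and Racke [JMR] proved it for radially symmetric solutions and a class of nonlinearities. See also [JR]. Radial symmetry removes the shear waves.
- In $\mathbb R^3$, the results of Ponce and Racke [PR] and of Xu and Zhou [XZ] require structural conditions on the quadratic terms.
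- The recent papers [B+, Bi] treat a particular free energy whose momentum equation is linear, on tori or with different boundary conditions.

For the linear problem, decay is never uniform on convex domains (Lebeau and Zuazua [LZ], Koch [Ko]). Geometric criteria for uniform decay are given in [LZ, BL]. For $d=2$, Lebeau and Zuazua proved polynomial decay under (D). For $d=3$, Duyckaerts [Du] proved polynomial decay for the more dissipative system of magnetoelasticity.

To my knowledge, two problems have remained open: global existence for (1.1) with general small data when $d\geq2$, and polynomial decay for linear thermoelasticity on generic three-dimensional domains.

### New results

For an integer $s\geq4$ put
$$
X(t)^2=\sum_{j=0}^s\|\partial_t^ju\|_{H^{s-j}}^2+\sum_{j=0}^{s-2}\|\partial_t^j\theta\|_{H^{s-j}}^2+\|\partial_t^{s-1}\theta\|^2 .
$$
At $t=0$ the time derivatives are computed from (1.1). The data are *compatible* if $X(0)<\infty$ and the functions $\partial_t^ju(0)$ for $j\le s-1$ and $\partial_t^j\theta(0)$ for $j\le s-2$ vanish on $\Gamma$. All small $C_c^\infty(\Omega)$ data are compatible.

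Call (1.1) *globally stable* if for all integers $p\ge3$ and $s\ge60p$ there are $\varepsilon_0,C>0$ such that compatible data with $X(0)\le\varepsilon_0$ have a unique global classical solution, and
$$
X(t)+(1+t)^p\|U(t)\|_{\mathcal H}\le CX(0)\qquad(t\ge0). \tag{1.2}
$$

A property of domains is *generic* if, for each smooth bounded domain $\Omega_0$, it holds for the image of $\Omega_0$ under a $C^\infty$-residual (hence dense) set of embeddings $\overline\Omega_0\to\mathbb R^d$.

**Theorem 1.** *Let $\psi$ and $\kappa$ be as above.*

1. *If $d=2$, then (1.1) is globally stable if and only if $\Omega$ satisfies (D). This condition is generic.*
2. *If $d=3$, then (1.1) is globally stable for generic $\Omega$. The generic set does not depend on $\psi$ or $\kappa$. Condition (D) is again necessary.*

**Theorem 2.** *Let $\Omega\subset\mathbb R^3$ satisfy (D) and the geometric condition (G) of Section 4.2. Then*
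$$
\|e^{t\mathcal A}\mathcal A^{-1}\|\le C(1+t)^{-1/26}. \tag{1.3}
$$
*Both conditions are generic.*

In particular, both theorems apply to generic strictly convex bodies arbitrarily close to a ball. The numbers $26$ and $60$ are not optimized, and I do not characterize all stable three-dimensional domains.

### Method

The nonlinear argument adapts the scheme that Lasiecka, Pokojovy and Wan [LPW] used for a thermoelastic plate. One differentiates only in time, recovers spatial derivatives by ellipticity, and closes with a barrier argument. Their linearization is exponentially stable, whereas ours in general is not. We show that the time derivatives can also compensate for the derivatives lost in a polynomial decay estimate. Combining decay of a low norm with a bound on a high norm follows Klainerman and Ponce [KP].

In three dimensions, weakly damped waves concentrate on planar billiard trajectories. This polarization effect appears in [LZ, BL]. Such trajectories cannot be removed by perturbing a convex body, since a diameter is one. The new point is that, generically, the divergence constraints at successive reflections violate the uncertainty principle.

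## 2. Reduction to shear quasimodes

A *shear quasimode* is a sequence $h\to0$ together with fields $w=w_h:\overline\Omega\to\mathbb C^d$ such that
$$
\|w\|=1,\qquad\|\operatorname{div}w\|=O(h^2),
$$
and each component of $w$ is a combination of Dirichlet eigenfunctions of $-\Delta$ whose eigenvalues satisfy $|\Lambda-h^{-2}|\le h$. Consequently
$$
w|_\Gamma=\Delta w|_\Gamma=0,\qquad\|(\Delta+h^{-2})w\|\le h,\qquad\|w\|_{H^k}=O(h^{-k})\quad(k\geq0). \tag{2.1}
$$

**Proposition 3.** *If $\Omega$ satisfies (D) and has no shear quasimode, then (1.3) holds.*

*Proof.* We have $\operatorname{Re}\langle\mathcal AU,U\rangle_{\mathcal H}=-\kappa\|\nabla\theta\|^2$. An eigenvector with eigenvalue $i\omega\neq0$ therefore has $\theta=0$, $\operatorname{div}u=0$ and $-\mu\Delta u=\omega^2u$. By (D), the spectrum misses $i\mathbb R$.

For a bounded Hilbert space semigroup with this property, the bound $\|(i\omega-\mathcal A)^{-1}\|=O(|\omega|^\alpha)$ implies $\|e^{t\mathcal A}\mathcal A^{-1}\|=O(t^{-1/\alpha})$ [BT, Theorem 2.4].

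Suppose the resolvent bound fails for $\alpha=26$. After complex conjugation if necessary, there are $\omega\to+\infty$ and unit vectors $U=(u,v,\theta)$ such that $f=(i\omega-\mathcal A)U$ has norm at most $\omega^{-26}$. Then $\|\theta\|_{H^1}=O(\omega^{-13})$ and $v=i\omega u-f_1$. The other two equations read
$$
\Delta^*u+\omega^2u=\gamma\nabla\theta-f_2-i\omega f_1,\qquad
i\omega\gamma\operatorname{div}u=\kappa\Delta\theta-ic\omega\theta+\gamma\operatorname{div}f_1+cf_3 .
$$
Since $\|u\|=O(\omega^{-1})$, the first gives $\|u\|_{H^2}=O(\omega)$. The second gives $\|\operatorname{div}u\|_{H^{-1}}=O(\omega^{-13})$. Interpolating between $H^{-1}(\Omega)$ and $H^1(\Omega)$ [LM, Chapter 1, §12] yields $\|\operatorname{div}u\|=O(\omega^{-6})$.

With $h=\sqrt\mu/\omega$, it follows that
$$
\|(\Delta+h^{-2})u\|_{H^{-1}}=O(h^6).
$$
Pairing with $u$ and using $\|U\|_{\mathcal H}=1$ shows that $\|u\|\asymp h$.

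Let $\Pi$ be the componentwise spectral projection onto $|\Lambda-h^{-2}|\le h$. Outside this window $\Lambda/|\Lambda-h^{-2}|\le1+h^{-3}$, so $\|u-\Pi u\|_{H^1}=O(h^3)$. Hence $\Pi u/\|\Pi u\|$ is a shear quasimode, a contradiction. ∎

## 3. Two dimensions

Polynomial decay in the plane is due to [LZ], with a better rate. We include an elementary proof of exactly the statement we need, in the spirit of Berenstein [Be].

**Proposition 4.** *A planar domain with a shear quasimode is a disc or an annulus.*

*Proof.* **Step 1: boundary data.** Interpolation between $L^2$ and $H^{24}$ gives $\|\operatorname{div}w\|_{H^2}=O(h^{-1/4})$. Put $\zeta=\partial_1w_2-\partial_2w_1$ and $\tau=(-\nu_2,\nu_1)$. Since $w=\Delta w=0$ on $\Gamma$, we have there
$$
\partial_\nu w=(\operatorname{div}w)\nu+\zeta\tau,\qquad\partial_\tau\zeta=\partial_\nu\operatorname{div}w .
$$
By the trace and Poincaré inequalities, on each component $\Gamma_j$ of $\Gamma$ there is a constant $\beta_j(h)$ with
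$$
h\partial_\nu w=\beta_j\tau+O_{L^2(\Gamma_j)}(h^{3/4}).
$$

Rellich's identity, with a vector field extending $\nu$, shows that the $\beta_j$ are bounded. With the vector field $x$, it gives $\int_\Gamma(x\cdot\nu)|h\partial_\nu w|^2\to2$. Along a subsequence the $\beta_j$ therefore converge, and not all limits vanish. Call $\Gamma_j$ *active* if its limit is nonzero.

For every smooth solution of $(\Delta+h^{-2})\varphi=0$ on $\overline\Omega$, Green's formula and (2.1) give
$$
\sum_j\beta_j\int_{\Gamma_j}\varphi\,\tau\,ds=O(h^{3/4})\|\varphi\|_{L^\infty(\Omega)}. \tag{3.1}
$$

**Step 2: active components are circles.** Let $\mathbf e=(\cos\phi,\sin\phi)$, and let primes denote $\phi$-derivatives. The angles for which both $\pm\mathbf e$ are regular values of $\nu$ form an open dense set. On an interval of such angles, the points where $\nu=\pm\mathbf e$ form distinct smooth branches $x_0(\phi),\dots,x_n(\phi)$. Suppose that $x_0$ lies on an active component.

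Put $\sigma_k=x_k\cdot\mathbf e$. Then $\sigma_k'=x_k\cdot\mathbf e'$, and $\varrho_k=\sigma_k+\sigma_k''\neq0$ is the radius of curvature up to sign. Take $\varphi=e^{-ix\cdot\mathbf e/h}$ in (3.1) and consider the $\mathbf e'$ component. Stationary phase gives
$$
\sum_ka_k|\varrho_k|^{1/2}e^{-i(\sigma_k-\sigma_0)/h}\longrightarrow0
$$
locally uniformly, with constants $a_k$ and $a_0\ne0$.

Every subinterval contains a smaller one on which each $\sigma_k-\sigma_0$ either has nowhere vanishing derivative or equals a constant $L_k$. Terms of the first kind tend weakly to zero. For terms of the second kind, $x_k=x_0+L_k\mathbf e$, so the $L_k$ are distinct and $\varrho_k=\varrho_0+L_k$. Passing to a subsequence, we obtain
$$
\sum \tilde a_k|\varrho_0+L_k|^{1/2}=0,\qquad\tilde a_0\ne0,
$$
where the sum runs over terms of the second kind.

The functions $t\mapsto|t+L_k|^{1/2}$ are linearly independent on every interval, by differentiation and Vandermonde's determinant. Thus $\varrho_0$ is constant on the smaller interval. On an active component, the derivative of the curvature therefore vanishes on a dense subset of the set where the curvature is nonzero. So the curvature is constant, and the component is a circle.

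**Step 3: identification of $\Omega$.** For $y\notin\overline\Omega$, take $\varphi=H_0^{(1)}(|x-y|/h)=O(h^{1/2})$ in (3.1). Locally uniformly in $y$,
$$
\sum_j\beta_jI_j(y)\to0,\qquad I_j(y)=h^{-1}\int_{\Gamma_j}H_0^{(1)}(|x-y|/h)\,\tau\,ds. \tag{3.2}
$$
By stationary phase, the $I_j$ are locally uniformly bounded off the focal set of $\Gamma$, which is closed and null. Off this set the inactive components can be dropped.

For a circle of radius $R$, use polar coordinates about its centre, and let $r_<$ and $r_>$ be the smaller and larger of $r$ and $R$. Graf's addition formula and the Bessel asymptotics give
$$
\pm I_j=\frac{2\pi R}hJ_1\!\left(\frac{r_<}h\right)H_1^{(1)}\!\left(\frac{r_>}h\right)\mathbf e_\phi
=4\sqrt{\frac Rr}\cos\left(\frac{r_<}h-\frac{3\pi}4\right)e^{i(r_>/h-3\pi/4)}\mathbf e_\phi+O(h).
$$

Place the origin at the centre of an active circle. Let $\mathcal R$ be the open ring between the two largest active circles with this centre, or the open disc if there is only one.

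Suppose $\mathcal R\not\subset\overline\Omega$. Choose a small ball in $\mathcal R\setminus\overline\Omega$ that avoids the focal set and the lines joining the origin to the other centres. Test (3.2) against $\chi(y)e^{i|y|/h}\mathbf e_\phi$, where $\chi\ge0$ is a bump function in this ball.

The largest active circle centred at the origin contributes a term with phase $e^{-i|y|/h}$, whose pairing stays bounded away from zero. Every other pairing has a nonstationary phase and tends to zero. This contradicts (3.2).

Hence $\mathcal R\subset\Omega$. Since $\partial\mathcal R\subset\Gamma$ and $\Omega$ is connected, $\mathcal R=\Omega$. ∎

Discs and annuli violate (D). Thus (1.3) holds for every planar domain satisfying (D).

## 4. Three dimensions

### 4.1 Standard tools

Assume that no line has contact of infinite order with $\Gamma$. Let $Z$ be $\overline\Omega\times S^2$, with each direction over $\Gamma$ identified with its reflection. We use three known facts.

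**(F) The billiard flow** [Hö, §24.3]. The Melrose–Sjöstrand generalized billiard flow $\Phi_t$ is a continuous flow on $Z$. On bounded time intervals, its rays consist of finitely many segments and geodesic arcs of $\Gamma$. The velocity $\dot x=\xi$ jumps only at transversal reflections. We call the points of transversal reflection the *vertices* of the ray.

**(P) Propagation of measures** ([GL] for convex domains, [BL, GSW] in general). Let $f_h\in H^2\cap H_0^1$ be bounded in $L^2$, with $\|(h^2\Delta+1)f_h\|=o(h)$. Any semiclassical measure of the zero extensions of $f_h$ is carried by $\overline\Omega\times S^2$ and has mass $\lim\|f_h\|^2$. Its image in $Z$ is $\Phi_t$-invariant.

Below, an *operator* is a semiclassical pseudodifferential operator that is compactly supported in $\Omega$, is compactly microlocalized, and has a symbol expansion in powers of $h$. We extend $\Phi_t$ to $|\xi|\neq1$ by letting rays move at speed $|\xi|$.

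**(E) Egorov's theorem with transversal reflections** (see [DZ, Appendix A]). Let $\mathcal U(t)=e^{ith\Delta/2}$, with Dirichlet conditions. Suppose that $\rho_0$ and $\Phi_t\rho_0$ lie over $\Omega$ and that the ray between them meets $\Gamma$ only transversally. If $P$ is microlocalized sufficiently close to $\Phi_t\rho_0$, then $\mathcal U(-t)P\,\mathcal U(t)$ is, up to $O(h^\infty)$ in norm, an operator with principal symbol $\sigma(P)\circ\Phi_t$.

### 4.2 The geometric condition

Write $S_A=d\nu(A)$ for the shape operator at $A\in\Gamma$. We regard a function of oriented lines as a function of $(x,\xi)$, through the line $x+\mathbb R\xi$. Poisson brackets are evaluated at $|\xi|=1$.

A ray is *planar* if it lies in one plane for all $t\in\mathbb R$. A planar ray is *nondegenerate* if it is nowhere tangent to $\Gamma$ and one of the following holds.

**(a)** It bounces between two points $A,B$ at distance $L$. The symmetric $2\times2$ matrices $K_A=I-LS_A$ and $K_B=I-LS_B$ do not commute, and $K_BK_A$ has two distinct eigenvalues in $\mathbb C\setminus\{0,1\}$.

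**(b)** It has three consecutive noncollinear vertices $A,B,C$, and
$$
\{\mathbf e\cdot\nu(A),\ \mathbf e\cdot\nu(C)\}\ne0. \tag{4.1}
$$
Here $A,B,C$ are continued as smooth functions of the oriented line $AB$ by the reflection law, and $\mathbf e$ is a smooth unit normal to the plane $ABC$.

**(G)** No line has contact of infinite order with $\Gamma$, and every planar ray is nondegenerate.

### 4.3 Absence of shear quasimodes

**Proposition 5.** *A domain satisfying (G) has no shear quasimode.*

*Proof.* Suppose $w$ is one, and extend it by zero. Pass to a subsequence for which
$$
\langle\operatorname{Op}_h(a)w_i,w_k\rangle\to\int a\,dM_{ik}\qquad\text{for all }a\in C_c^\infty(T^*\mathbb R^3).
$$
The matrix measure $M$ is positive semidefinite, and $\mathfrak m=\operatorname{tr}M$ is a probability measure. Since $w|_\Gamma=0$, extension by zero commutes with divergence. Hence $\sum_i\xi_iM_{ik}=0$.

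**Step 1: $\mathfrak m$ is carried by planar rays.** Apply (P) to all linear combinations of the components of $w$. By polarization, each $M_{ik}$ is invariant on $Z$. Each ray spends zero time at its vertices, so Fubini's theorem shows that transversal boundary points form an $\mathfrak m$-null set. Thus $\xi$ is well defined almost everywhere on $Z$.

Write $M=m\,\mathfrak m$, with $\operatorname{tr}m=1$. For each $t$ we have $m\circ\Phi_t=m$ almost everywhere. By Fubini's theorem again, almost every $\rho$ satisfies
$$
\sum_i\xi_i(\Phi_t\rho)\,m_{ik}(\rho)=0\qquad\text{for all $k$ and almost all $t$}.
$$
The real or imaginary part of some column of $m(\rho)$ is a fixed nonzero vector orthogonal to the velocity. So the ray through $\rho$ is planar.

The support of $\mathfrak m$ is invariant, and therefore contains a planar ray. Choose a point $\rho_0$ over the interior of its chord $AB$, with $A,B$ as in (a) or (b). We will reach a contradiction by showing that $M=0$ near $\rho_0$.

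**Step 2: constraints at $\rho_0$.** For $r=1,2$, consider rows $P=(P_1,P_2,P_3)$ of operators such that $\|\sum_iP_iw_i\|=O(h^r)$. Let $\mathcal M_r$ be the set of germs at $\rho_0$ of their principal symbols. These sets are modules over the smooth scalar germs, and $\mathcal M_2\subset\mathcal M_1$.

If $q\in\mathcal M_1$, then $\sum_iq_iM_{ik}=0$ near $\rho_0$. It therefore suffices to prove that
$$
\mathcal V:=\{q(\rho_0):q\in\mathcal M_1\}=\mathbb C^3 .
$$

For rays starting near $\rho_0$, let $\xi^{(j)}$ be the unit direction of the $j$-th chord, with $j=0$ for the chord near $AB$. We claim that
$$
\xi^{(j)}\in\mathcal M_2\qquad(j\in\mathbb Z). \tag{4.2}
$$
Choose $t$ so that $\Phi_t\rho_0$ is inside the $j$-th chord, and let $P$ be a microlocal cutoff of $-ih\operatorname{div}$ there. Then $Pw=O(h^3)$. The spectral localization of $w$ gives $\mathcal U(t)w=e^{-it/(2h)}w+O(h^2)$. Hence $\mathcal U(-t)P\,\mathcal U(t)w=O(h^2)$, and (E) proves (4.2).

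We next claim that, for scalar germs $f,g$ vanishing at $\rho_0$ and any vector germ $q$,
$$
fq,\ gq\in\mathcal M_2\ \text{ and }\ \{f,g\}(\rho_0)\ne0\quad\Longrightarrow\quad q(\rho_0)\in\mathcal V. \tag{4.3}
$$
Let $P,P'$ be corresponding rows, with Weyl symbols $fq+hq_1+\cdots$ and $gq+hq_1'+\cdots$ near $\rho_0$. Let $F,G$ quantize $\chi f,\chi g$, where $\chi$ has small support and equals $1$ near $\rho_0$.

The principal symbol of $FP'-GP$ vanishes identically. So $R=ih^{-1}(FP'-GP)$ is a row of operators, and $Rw=O(h)$. Near $\rho_0$ its principal symbol is
$$
\tfrac12\big(\{f,gq\}-\{g,fq\}\big)+i(fq_1'-gq_1).
$$
At $\rho_0$ this equals $\{f,g\}q$, which proves (4.3).

**Step 3: case (b).** The germs $\xi^{(0)}$ and $\xi^{(1)}$ span $\mathbf e^\perp$. The normals $\nu(A)$ and $\nu(C)$ are smooth multiples of $\xi^{(0)}-\xi^{(-1)}$ and $\xi^{(2)}-\xi^{(1)}$, so they belong to $\mathcal M_2$. Subtracting their components in $\mathbf e^\perp$ gives
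$$
(\mathbf e\cdot\nu(A))\,\mathbf e,\quad(\mathbf e\cdot\nu(C))\,\mathbf e\ \in\mathcal M_2 .
$$
Both scalar factors vanish at $\rho_0$, because the ray is planar. By (4.1) and (4.3), $\mathbf e(\rho_0)\in\mathcal V$. Thus $\mathcal V=\mathbb C^3$.

**Step 4: case (a).** Take $A=0$ and $B=L\mathbf e_3$. Let $y_j\in\mathbb R^2$ be the horizontal positions of the successive vertices of a nearby ray, with even $j$ near $A$. The pair $(y_0,y_1)$ gives coordinates on nearby lines. The linearized reflection law is
$$
y_{j+1}+y_{j-1}=2K_jy_j, \tag{4.4}
$$
where $K_j=K_A$ for even $j$ and $K_j=K_B$ for odd $j$.

By (4.2), $\mathcal M_2$ contains the horizontal vector germs
$$
\eta_j=\frac{\xi^{(j)}}{\xi^{(j)}\cdot\mathbf e_3}-\frac{\xi^{(j-1)}}{\xi^{(j-1)}\cdot\mathbf e_3}
=\frac{(-1)^j}L(y_{j+1}-y_{j-1})+O(|y_0|^2+|y_1|^2).
$$
We show that the linear parts of $\eta_0,\dots,\eta_7$ are linearly independent.

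Let $K_BK_Aa=\Lambda a$ with $a\neq0$. Choose $z$ with $(z+z^{-1})^2=4\Lambda$, and put $b=2K_Aa/(z+z^{-1})$. Then
$$
y_{2k}=z^{2k}a,\qquad y_{2k+1}=z^{2k+1}b
$$
solves (4.4). By (a), $z^2$ takes four distinct values as $\Lambda$ and $z$ vary, and none equals $1$. The vectors $a,b$ are independent. Otherwise $K_A$ and $K_B$ would share an eigenvector and, being real symmetric $2\times2$ matrices, would commute.

Suppose that $\sum_{j=0}^7\alpha_j(y_{j+1}-y_{j-1})=0$ on all solutions of (4.4). Evaluating on the solutions above gives
$$
(z-z^{-1})\Big[b\sum_{k=0}^3\alpha_{2k}z^{2k}+za\sum_{k=0}^3\alpha_{2k+1}z^{2k}\Big]=0 .
$$
Both sums are polynomials of degree at most three in $z^2$ with four roots. So all $\alpha_j$ vanish, as required.

Now use as coordinates on lines
$$
Y_i=x_i-x_3\xi_i/\xi_3,\qquad Y_{i+2}=\xi_i/\xi_3\qquad(i=1,2).
$$
They vanish at $\rho_0$. By Hadamard's lemma, $\eta_0,\dots,\eta_7$ are smooth linear combinations of the eight germs $Y_n\mathbf e_i$, where $1\le n\le4$ and $i=1,2$. We have just shown that the coefficient matrix is invertible at $\rho_0$. Hence every $Y_n\mathbf e_i$ lies in $\mathcal M_2$.

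Since $\{Y_1,Y_3\}(\rho_0)=\pm1$, (4.3) gives $\mathbf e_1,\mathbf e_2\in\mathcal V$. Also $\mathbf e_3=\xi^{(0)}(\rho_0)\in\mathcal V$. Thus $\mathcal V=\mathbb C^3$. ∎

### 4.4 Genericity

**Proposition 6.** *Condition (D) is generic for $d=2,3$, and (G) is generic for $d=3$.*

*Proof.* The argument for (D) is classical. The Dirichlet spectrum is generically simple [Uh]. In that case a real eigenfield has the form $\varphi a$ with $a\ne0$ constant. Zero divergence means $a\cdot\nabla\varphi=0$, which forces $\varphi=0$ by the boundary condition.

For (G) we use multijet transversality [GG, Chapter II, Theorem 4.13], as is usual in billiard theory [PS]. It has the following consequence. Fix a semialgebraic condition of codimension greater than $2n$ on the jets of a surface at $n$ distinct points, including their positions. Then generically no $n$ distinct points of $\Gamma$ satisfy it. We exclude countably many such conditions.

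*Local conditions.* At a point of $\Gamma$, choose an orthonormal tangent frame and write $\Gamma$ as $x_3=f(x_1,x_2)$, with $f(0)=0$ and $\nabla f(0)=0$. Consider the two systems
$$
\partial_1^kf(0)=0\quad(2\le k\le5),\qquad\qquad\partial_1^k\partial_2f(0)=0\quad(1\le k\le4).
$$
Each consists of four independent equations, and the frame has one parameter. So the condition that one of these systems holds in some frame has codimension at least $3$, and generically never occurs. Excluding the first system excludes contact of infinite order.

Excluding the second shows that, for every plane $\mathcal P$, the compact set
$$
N_{\mathcal P}=\{x\in\Gamma\cap\mathcal P:\nu(x)\text{ is parallel to }\mathcal P\}
$$
is finite. Indeed, at an accumulation point we could take $\mathcal P=\{x_2=0\}$, and $\partial_2f(x_1,0)$ would vanish to infinite order at $0$.

Consider a ray lying in $\mathcal P$. Its vertices belong to $N_{\mathcal P}$. On a geodesic arc of $\Gamma$, the acceleration is normal and not identically zero, so such an arc would make $N_{\mathcal P}$ infinite. The ray is therefore polygonal, with finitely many distinct vertices $x_1,\dots,x_n$, where $n\ge2$.

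*Vertices and tangencies.* Choose one passage $x_{a(i)}\to x_i\to x_{b(i)}$ through each vertex. The reflection law says that
$$
\nu(x_i)\ \text{ is a positive multiple of }\ \frac{x_i-x_{a(i)}}{|x_i-x_{a(i)}|}+\frac{x_i-x_{b(i)}}{|x_i-x_{b(i)}|}\ne0. \tag{4.5}
$$
For fixed index maps $a,b$, this determines the normals from the positions. It is a condition of codimension $2n$.

Four coplanar vertices, or three collinear ones, impose a further condition on the positions. Hence generically $n\le3$, and the vertices are noncollinear if $n=3$.

A point of tangency inside a chord is then distinct from all the vertices. It adds one point and three conditions: two for lying on the chord and one for tangency. Since $2n+3>2(n+1)$, generically there is no tangency.

*Two vertices.* Each way in which (a) can fail is a nontrivial polynomial equation in $(S_A,S_B)$. Together with (4.5), this gives codimension at least $5>4$.

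*Three vertices.* Some three consecutive vertices $A,B,C$ are distinct, since otherwise the ray would alternate between two points. Use these passages in (4.5). The bracket (4.1) depends semialgebraically on the 2-jets of $\Gamma$ at these points. For fixed positions and normals, it is a polynomial in $(S_A,S_B,S_C)$. If this polynomial is nonzero, failure of (b) has codimension at least $7>6$.

To see that it is nonzero, take $S_A=\alpha I$, $S_B=0$ and $S_C=\beta I$. Let $\mathbf e_0$ be the value of $\mathbf e$ on the reference ray. It is tangent to $\Gamma$ at all three points, so
$$
d(\mathbf e\cdot\nu(A))=\nu(A)\cdot d\mathbf e+\alpha\,\mathbf e_0\cdot dA,\qquad
d(\mathbf e\cdot\nu(C))=\nu(C)\cdot d\mathbf e+\beta\,\mathbf e_0\cdot dC .
$$
The differentials $d\mathbf e,dA,dC$ do not depend on $\alpha,\beta$. Thus the coefficient of $\alpha\beta$ in (4.1) is $\{\mathbf e_0\cdot A,\mathbf e_0\cdot C\}$.

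Put $y=\mathbf e_0\cdot B$ and $\eta=\mathbf e_0\cdot\xi^{(0)}$, so that $\{y,\eta\}=\pm1$ on the reference line. Since $S_B=0$, reflection at $B$ preserves $\eta$ to first order. Therefore
$$
\mathbf e_0\cdot dA=dy-|AB|\,d\eta,\qquad\mathbf e_0\cdot dC=dy+|BC|\,d\eta .
$$
The coefficient is $\pm(|AB|+|BC|)\ne0$. ∎

Propositions 3, 5 and 6 prove Theorem 2.

## 5. The nonlinear problem

**Proposition 7.** *If (1.3) holds, then (1.1) is globally stable.*

We use the local existence theorem [JR, Theorem 5.2] in the following form.

**(L)** Let $s\geq4$. Compatible data with $X(0)$ small have a unique solution on an interval whose length depends only on an upper bound for $X(0)$. Each derivative appearing in $X$ is continuous in time with values in the indicated space, and $\partial_t^{s-1}\theta\in L^2_tH_0^1$.

Since the solutions are small, the coefficients may be modified away from $0$ to make them uniformly elliptic.

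Write $Q$ for $\kappa\nabla\theta$. The estimates below use only that $Q$ is a smooth function of $(\nabla u,\theta,\nabla\theta)$ equal to $\kappa\nabla\theta$ up to quadratic terms. They therefore also apply to any such nonlinear heat flux for which (L) holds.

Fix $p\ge3$ and $s\ge60p$. Put $V=(u,\theta)$ and
$$
\ell_m(t)=\sum_{|\alpha|\le m}\|\partial_{t,x}^\alpha V(t)\|_{L^\infty},\qquad\ell=\ell_{\lfloor s/2\rfloor+2}.
$$
Sobolev embedding gives $\ell\le CX$. We work on an interval $[0,T]$ on which $X\le\delta$, for a small fixed $\delta$. All constants are independent of $T$.

We repeatedly use the following *product rule*. Apply at most $s$ derivatives to a smooth function of $(\partial^\alpha V)_{|\alpha|\le2}$, and consider a resulting term with at least two factors. All its factors but one have order at most $\lfloor s/2\rfloor+2$. Its $L^2$ norm is therefore at most $C\ell$ times the $L^2$ norm of a factor of highest order. The quantity $X$ controls every derivative of $V$ of order at most $s$, except $\partial_t^s\theta$ and $\nabla\partial_t^{s-1}\theta$.

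### 5.1 Recovery of spatial derivatives

Divide the heat equation by $1+\theta$, and write (1.1) as
$$
u_{tt}-\Delta^*u+\gamma\nabla\theta=N_1,\qquad c\theta_t-\kappa\Delta\theta+\gamma\operatorname{div}u_t=N_2. \tag{5.1}
$$
The $N_i$ are smooth functions of $(\nabla u,\nabla^2u,\nabla u_t,\theta,\theta_t,\nabla\theta,\nabla^2\theta)$ that vanish to second order at $0$. The product rule gives $\|\partial_t^jN_i\|_{H^{s-2-j}}\le C\ell X$ for $j\le s-2$.

Time derivatives preserve the boundary conditions. Elliptic regularity therefore yields
$$
\begin{aligned}
\|\partial_t^j\theta\|_{H^{s-j}}&\le C\big(\|\partial_t^{j+1}\theta\|_{H^{s-j-2}}+\|\partial_t^{j+1}u\|_{H^{s-j-1}}+\ell X\big),\\
\|\partial_t^ju\|_{H^{s-j}}&\le C\big(\|\partial_t^{j+2}u\|_{H^{s-j-2}}+\|\partial_t^j\theta\|_{H^{s-j-1}}+\ell X\big).
\end{aligned}
$$
Apply these for $j=s-2,\dots,0$ in turn, and absorb $C\ell X$. The reverse inequality being immediate, we get
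$$
X^2\asymp\sum_{j=0}^{s-1}\|\partial_t^jU\|_{\mathcal H}^2. \tag{5.2}
$$

### 5.2 The high-order energy

Put $z=(\nabla u,\theta)$ and
$$
\mathsf C=\psi_{FF}(z),\qquad\mathsf B=\psi_{F\theta}(z),\qquad a=-\psi_{\theta\theta}(z),\qquad b=(1+\theta)^{-1}.
$$
For $0\le j\le s-1$, the functions $v=\partial_t^ju$ and $\phi=\partial_t^j\theta$ satisfy
$$
v_{tt}=\operatorname{div}(\mathsf C\nabla v+\mathsf B\phi)+f_j,\qquad
a\phi_t-\mathsf B:\nabla v_t=b\operatorname{div}(\kappa\nabla\phi+r_j)+g_j, \tag{5.3}
$$
where
$$
\begin{aligned}
f_j&=\operatorname{div}\big(\partial_t^j\psi_F(z)-\psi_{Fz}(z)\partial_t^jz\big),\\
g_j&=\partial_t^{j+1}\psi_\theta(z)-\psi_{\theta z}(z)\partial_t^{j+1}z+[\partial_t^j,b]\operatorname{div}Q,\\
r_j&=\partial_t^j(Q-\kappa\nabla\theta).
\end{aligned}
$$
All three remainders are at least quadratic. Neither $f_j$ nor $g_j$ contains $\partial_t^s\theta$, $\nabla\partial_t^{s-1}\theta$, or a derivative of order greater than $s$. Hence
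$$
\|f_j\|+\|g_j\|\le C\ell X,\qquad\|r_j\|\le C\ell\,(X+\|\nabla\phi\|).
$$

For small $\delta$, the energy
$$
E_j=\tfrac12\int_\Omega\big(|v_t|^2+\mathsf C\nabla v:\nabla v+a\phi^2\big)
$$
is comparable to $\|\partial_t^jU\|_{\mathcal H}^2$. Test (5.3) with $v_t$ and $\phi$. The coupling terms cancel, because $\langle\mathsf B:\nabla v_t,\phi\rangle=-\int v_t\cdot\operatorname{div}(\mathsf B\phi)$. We obtain
$$
\begin{aligned}
E_j'&=\tfrac12\int(\mathsf C_t\nabla v:\nabla v+a_t\phi^2)+\int(f_j\cdot v_t+g_j\phi)-\int\nabla(b\phi)\cdot(\kappa\nabla\phi+r_j)\\
&\le C\ell X^2-\tfrac\kappa2\|\nabla\phi\|^2 .
\end{aligned}
$$
This remains valid in integrated form for $j=s-1$. Indeed, (L) and (5.3) give $v_{tt}-\operatorname{div}(\mathsf C\nabla v)\in L^2_tL^2_x$, $\phi\in L^2_tH_0^1$ and $\phi_t\in L^2_tH^{-1}$. The coefficients are $C^2$, so the energy identities for weak solutions apply [LM, Chapter 3].

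Summing over $j$ and using (5.2) and Gronwall's inequality gives
$$
X(t)\le CX(0)\exp\Big(C\int_0^t\ell(t')\,dt'\Big). \tag{5.4}
$$

### 5.3 Decay and the barrier argument

Let $\varepsilon=X(0)$, which we may assume positive, and define
$$
Y(T)=\sup_{0\le t\le T}\big(X(t)+(1+t)^p\|U(t)\|_{\mathcal H}\big).
$$
By (5.4), the bound $\ell\le C\delta$, and (L), the solution exists past $t=1$ when $\varepsilon$ is small, and $Y(1)\le C_1\varepsilon$.

Suppose that $T\ge1$ and $Y=Y(T)\le\delta$. Each $t\in[0,T]$ lies in a unit interval $J\subset[0,T]$, on which
$$
\|V\|_{L^2(J\times\Omega)}\le CY(1+t)^{-p},\qquad\|V\|_{H^{s-1}(J\times\Omega)}\le CY .
$$
Interpolation and Sobolev embedding on $J\times\Omega$, which has dimension at most four, give
$$
\ell_m(t)\le CY(1+t)^{-p\left(1-\frac{m+3}{s-1}\right)}\qquad(m\le s-4).
$$
Set $k=26p$. Since $s\ge60p\ge180$, we have $(s/2+5)/(s-1)\le5/9$ and $(k+5)/(s-1)\le1/2$. Therefore
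$$
\ell(t)\le CY(1+t)^{-4/3},\qquad\ell_{k+2}(t)\le CY(1+t)^{-p/2}. \tag{5.5}
$$
The first bound is integrable, so (5.4) gives $X\le C\varepsilon$ on $[0,T]$.

Next write (5.1) as $U_t=\mathcal AU+\mathcal N$, with $\mathcal N=(0,N_1,N_2/c)$. Since $\mathcal N$ is quadratic, the second bound in (5.5) gives
$$
\|\partial_t^j\mathcal N(t)\|_{\mathcal H}\le CY^2(1+t)^{-p}\qquad(j\le k). \tag{5.6}
$$
By (1.3),
$$
\|e^{t\mathcal A}\mathcal A^{-k}\|\le\|e^{t\mathcal A/k}\mathcal A^{-1}\|^k\le C(1+t)^{-p}. \tag{5.7}
$$

The forcing $\mathcal N$ need not satisfy the boundary conditions that define $D(\mathcal A^k)$. We therefore apply (5.7) to the time-differentiated equation. Iterating $U=\mathcal A^{-1}(U_t-\mathcal N)$ and using Duhamel's formula for $\partial_t^kU$, we find
$$
U(t)=e^{t\mathcal A}\mathcal A^{-k}\partial_t^kU(0)+\int_0^te^{(t-t')\mathcal A}\mathcal A^{-k}\partial_t^k\mathcal N(t')\,dt'-\sum_{j=0}^{k-1}\mathcal A^{-j-1}\partial_t^j\mathcal N(t).
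$$
Since $p>1$, (5.6) and (5.7) yield $\|U(t)\|_{\mathcal H}\le C(\varepsilon+Y^2)(1+t)^{-p}$.

We have proved that, for some $C_2\ge C_1$,
$$
Y(T)\le C_2\varepsilon+C_2Y(T)^2\qquad\text{whenever }T\geq1\text{ and }Y(T)\le\delta .
$$
If $2C_2\varepsilon\le\delta$ and $4C_2^2\varepsilon<1$, the continuous function $Y$ can never reach $2C_2\varepsilon$. By (L), the solution is global, and it satisfies (1.2). This proves Proposition 7. ∎

### 5.4 Proof of Theorem 1

Sufficiency and genericity follow from Propositions 3–7.

For necessity, assume global stability, and take data $\varepsilon U_0$ with $U_0\in C_c^\infty(\Omega)$. By (1.2), the solution $U_\varepsilon$ has $X=O(\varepsilon)$, so $\|\mathcal N\|_{\mathcal H}=O(\varepsilon^2)$. Duhamel's formula gives $\varepsilon^{-1}U_\varepsilon(t)\to e^{t\mathcal A}U_0$ as $\varepsilon\to0$, for each $t$.

Passing to the limit in (1.2) shows that $e^{t\mathcal A}U_0\to0$ as $t\to\infty$. By density and contractivity, every orbit tends to zero. If (D) failed, an eigenfield $w$ would give an eigenvector $(w,i\omega w,0)$ of $\mathcal A$ with imaginary eigenvalue $i\omega$, whose orbit does not decay. Hence (D) holds. ∎
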